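\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\GSpin}{{\rm GSpin}}
\newcommand{\PGSp}{{\rm PGSp}}
\newcommand{\PGSO}{{\rm PGSO}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\X}{{\rm X}}
\newcommand{\Frob}{{\rm Frob}}
\newcommand{\sms}{{\rm ss}}
\newcommand{\FS}{{\rm FS}}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\spin}{spin}
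\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tran}{Tran}
\newcommand{\ps}{\par\smallskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Local-global compatibility for ${\rm PGSp}(2n)$, up to conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cohomological cuspidal representation of $\PGSp_{2n}$ over a totally real field, with a Steinberg component, and let $\rho_\pi$ be its $\GSpin_{2n+1}$-valued $\ell$-adic Galois representation. We show that at any other finite place $v\nmid \ell$, the L-packet of $\pi_v$ determines the local parameter of $\rho_\pi$ up to conjugacy, and not only up to element conjugacy. This defines a bijection between the tempered L-packets of $\PGSp_{2n}$ at $v$ and the conjugacy classes of $\Spin(2n+1)$-valued Langlands parameters.
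\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, let $W$ be its Weil group, and let $n\geq 2$ be an integer. By a {\it parameter} we mean a continuous morphism $\phi: W\times \SU(2)\rightarrow \Spin(2n+1)$. The local Langlands conjecture asks for a bijection between the conjugacy classes of parameters and the tempered L-packets of $\PGSp_{2n}(K)$, such that:\ps

(L1) after projection to $\SO(2n+1)$, it gives Arthur's correspondence for ${\rm Sp}_{2n}(K)$,\ps

(L2) it computes the restrictions to $W$ of the Galois representations attached to automorphic forms.\ps

\noindent The packets were constructed by Xu \cite{Xu18}. Condition (L1) determines the parameter $\phi$ of a packet only up to multiplication by a character $\eta: W\rightarrow\{\pm1\}$, so the problem is to make a choice among these twists for which (L2) holds.\ps

For $n=2$ the spin representation separates the conjugacy classes of parameters, and the theory is complete \cite{GT11,Sor10,Mok14}. For $n\geq 3$, Chenevier and Gan \cite{CG23} have shown that $\Spin(2n+1)$ is unacceptable, and that this affects every $K$: there are pairs $\phi$, $\eta\phi$ which are element conjugate without being conjugate. Such parameters become isomorphic in every linear representation. No $L$-function or $\gamma$-factor tells them apart, nor does the action of $W$ on the cohomology of a Shimura variety. This is why the correspondence of Gan and Savin for $\PGSp_6$ \cite[App.~C]{GS23} takes its values in a quotient of the set of conjugacy classes.\ps

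For general $n$, Xu has constructed bijections which satisfy (L1) and respect endoscopy \cite{Xu21}. They depend on auxiliary choices, made without reference to Galois representations. Fargues and Scholze \cite{FS26} attach a semisimple parameter to every representation, and the work of Daniels, van Hoften, Kim and Zhang \cite{DHKZ26} relates it to Shimura varieties, but only through the spin representation. The purpose of this paper is to obtain (L1) and (L2) together, for all $n$ and all $p$, with conjugacy in the usual sense.\ps

Fix a totally real field $F$ and a place $v$ of $F$ with $F_v=K$. Fix also a prime $\ell\neq p$ and an isomorphism $\iota:\CC\simeq\Ql$. Let $\cA_n$ be the set of cohomological cuspidal automorphic representations $\pi$ of $\PGSp_{2n}(\Ad_F)$ which are a twist of the Steinberg representation at some finite place other than $v$. To each of them, Kret and Shin \cite{KS23} attach a morphism
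$$\rho_\pi:{\rm Gal}(\overline F/F)\longrightarrow \GSpin_{2n+1}(\Ql).$$
They determine its Frobenius classes at the good primes, and its projection to $\SO_{2n+1}$. Its Frobenius semisimplified Weil--Deligne representation at $v$, in the unitary normalization, is a parameter which we denote by $\phi_\pi$ (see \S\ref{sec:galois}).

\begin{thm}\label{thm:main}
There is a unique map $\cL$, from the tempered L-packets of $\PGSp_{2n}(K)$ to the conjugacy classes of parameters, with the following properties:
\begin{itemize}
\item[(i)] for all $\pi\in\cA_n$, the parameter $\phi_\pi$ lies in $\cL(P)$, where $P$ is the packet of $\pi_v$;\ps
\item[(ii)] for each discrete packet $P_M$ of a Levi subgroup $M$, there is an $\widehat M$-valued parameter $\phi_M$ such that $\phi_M\widehat\chi$ lies in $\cL(\Ind(P_M\otimes\chi))$ for all unitary unramified characters $\chi$ of $M(K)$.
\end{itemize}
The map $\cL$ is a bijection, satisfies {\rm (L1)}, and commutes with quadratic twists. On the packets induced from the Siegel parabolic subgroup, it is given by the local Langlands correspondence for general linear groups.
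\end{thm}

Here $\widehat\chi$ is the unramified morphism from $W$ to the center of $\widehat M$ which is dual to $\chi$. The following consequence does not mention $\cL$.

\begin{coro}\label{cor:main}
For $\pi,\pi'\in\cA_n$, the parameters $\phi_\pi$ and $\phi_{\pi'}$ are conjugate in $\Spin(2n+1)$ if, and only if, $\pi_v$ and $\pi'_v$ lie in the same L-packet.
\end{coro}

Let us explain how the proof detects a sign that no trace can see. If $\phi$ and $\eta\phi$ are element conjugate, then $\phi(\gamma)$ has the eigenvalue $-1$ in the standard representation whenever $\eta(\gamma)=-1$. One would like to deform $\phi$ so as to remove this eigenvalue, but a discrete parameter is rigid. However, the {\it double} $\psi\oplus\psi$ of an orthogonal representation $\psi$ is never rigid, since it deforms to $\psi|\cdot|^{s}\oplus\psi|\cdot|^{-s}$.

We therefore choose an automorphic representation $\tau$ of an even orthogonal group which repeats the parameter of $\pi$ at $v$, and we form the endoscopic lift of $(\pi,\tau)$ to a definite form of a larger group $\PGSp_{2N}$. This lift is an $\ell$-adic specialization of forms with a Steinberg component. We show that the parameters at $v$ of these forms really do move in the direction $s$. For generic $s$, the eigenvalues of $W$ on the cohomology of a Shimura variety suffice to find the sign. We then return to the lift by specializing the invariants of {\it several} elements of $W$, which do determine conjugacy. The outcome is that the product of the signs of $\pi$ and $\tau$ is a local quantity. As the same $\tau$ serves for $\pi$ and $\pi'$, these two have the same sign.\ps

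Sections~\ref{sec:notations} and~\ref{sec:galois} state the results that we use and treat generic $s$. The specialization is carried out in Section~\ref{sec:siegel} and the doubling in Section~\ref{sec:doubling}, where Theorem~\ref{thm:main} is proved. The Appendix contains the proof of a density statement. Several tools have well-known antecedents. Doubled parameters are used, for other purposes, in \cite{Art13} and \cite{Xu21}. The interpolation of local-global compatibility through the Bernstein center, and the semicontinuity of monodromy, are familiar from the theory of eigenvarieties \cite{BC09}. The density statement is in the spirit of those of \cite{EP20} and \cite{FiS21} for supercuspidal points.

\begin{remark}\label{rem:scope}
{\rm (On the scope of the theorem.)}
The bijection $\cL$ is attached to $(F,v,\ell,\iota)$. It should depend only on $K$, and its semisimplification should be the map of Fargues and Scholze. We prove this only for the packets induced from the Siegel parabolic subgroup. Moreover, like \cite{Xu18} and \cite{KS23}, this paper relies on Arthur's classification \cite{Art13}, hence on the twisted weighted fundamental lemma.
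\end{remark}

\section{General notations on parameters and packets}\label{sec:notations}

We identify $\CC$ and $\Ql$ by means of $\iota$. Frobenius elements are geometric, $|\cdot|$ is the norm character of $W$, square roots of positive numbers are positive, and parabolic induction is normalized. The symbol $\sim$ denotes conjugacy. If $\phi$ is a continuous morphism defined on $W\times\SU(2)$, we extend it to $W\times{\rm SL}_2(\CC)$ and set $\phi^{\sms}(\gamma)=\phi(\gamma,{\rm diag}(|\gamma|^{1/2},|\gamma|^{-1/2}))$ for $\gamma\in W$.\ps

The complex group $\GSpin_k$ has a projection $\std$ to $\SO_k$, a spinor norm with kernel $\Spin_k$, and a faithful representation $\spin$, which for $k$ even is the sum of the two half-spin representations. For $N=n+m$ there is a natural morphism
$$j:\GSpin_{2n+1}\times\GSpin_{2m}\longrightarrow\GSpin_{2N+1}.$$
It is injective on each factor, and its image is the inverse image of $\SO_{2n+1}\times\SO_{2m}$. A computation on a maximal torus gives
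\begin{equation}\label{eq:spin}
\begin{gathered}
\tr\spin j(g,h)=\tr\spin g\cdot\tr\spin h,\\
\tr\spin g=0\iff -1\text{ is an eigenvalue of }\std g .
\end{gathered}
\end{equation}

\begin{definition}
Let $\psi$ be a semisimple orthogonal representation of a group. We denote by $\X(\psi)$ the group of characters generated by the determinants of the orthogonal irreducible summands of $\psi$. We say that $\psi$ is {\rm of Siegel type} if it has the form $\sigma\oplus1\oplus\sigma^\vee$. Equivalently, $1$ is the only orthogonal irreducible representation with odd multiplicity in $\psi$.
\end{definition}

\begin{lemma}\label{lem:X}
Let $r$ and $r'$ be semisimple morphisms from a group to $\Spin_{2n+1}(\CC)$.
\begin{itemize}
\item[(i)] If $\std r\simeq\std r'$, then $r'\sim\eta r$ for some character $\eta$ with values in $\{\pm1\}$.
\item[(ii)] We have $\eta r\sim r$ if, and only if, $\eta\in\X(\std r)$.
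\item[(iii)] If $\psi$ is a bounded orthogonal representation of $W\times\SU(2)$, then $\X(\psi)=\X(\psi^{\sms})$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) is the acceptability of $\SO_{2n+1}$. Assertion (ii) is \cite[Prop.~3.6]{CG23}, applied to a maximal compact subgroup of the Zariski closure of the image. For (iii), write $\psi$ as a sum of irreducible representations $\alpha\otimes S_a$, where $S_a$ is the $a$-dimensional irreducible representation of $\SU(2)$. As $\alpha$ is bounded, $\alpha|\cdot|^t$ is not self-dual for real $t\neq0$. Hence both groups are generated by the $\det\alpha$ with $\alpha$ orthogonal and $a$ odd.
\end{proof}

The next lemma is a standard property of pure Weil--Deligne representations.

\begin{lemma}\label{lem:pure}
Let $\psi$ and $\psi'$ be semisimple representations of $W\times\SU(2)$ with $\psi^{\sms}\simeq\psi'^{\,\sms}$, and let ${\rm N},{\rm N}'$ be their monodromy operators. If $\psi$ is bounded and $\rk {\rm N}'^{\,k}\geq\rk {\rm N}^k$ for all $k$, then $\psi'\simeq\psi$.
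\end{lemma}

\begin{proof}
Grade the space $V$ of $\psi^{\sms}$ by Frobenius weights. Both monodromy operators lower the weight by $2$, so their $k$-th powers have rank at most $\sum_i\min(\dim V_i,\dim V_{i-2k})$. The bound is attained by ${\rm N}^k$, hence by ${\rm N}'^{\,k}$. Thus ${\rm N}'^{\,k}:V_k\rightarrow V_{-k}$ is bijective for all $k$, which means that $\psi'$ is bounded. In a bounded representation, the multiplicity of $\alpha\otimes S_{a+1}$ is the difference of the multiplicities of $\alpha|\cdot|^{a/2}$ and $\alpha|\cdot|^{a/2+1}$ in $V$.
\end{proof}

We now state what we need about L-packets, from \cite{Art13}, \cite[Prop.~6.27]{Xu16} and \cite[Thm.~4.6]{Xu18}. A summary is given in \cite[\S 2.1]{Xu21}. All packets are tempered, the group $\PGSO_{2m}$ is split, and its packets are taken up to outer automorphism.\ps

(P1) A tempered representation $\pi$ of $\PGSp_{2n}(K)$ or $\PGSO_{2m}(K)$ has a {\it standard parameter} $\psi(\pi)$, namely Arthur's parameter for its restriction to ${\rm Sp}_{2n}(K)$ or $\SO_{2m}(K)$. This is a bounded orthogonal representation of $W\times\SU(2)$ of determinant $1$, which depends only on the packet of $\pi$. The representations so obtained are exactly those which lift to the spin group. The packets of $\PGSp_{2n}(K)$ with standard parameter $\psi$ are permuted transitively by the quadratic twists, with stabilizer $\X(\psi)$.\ps

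(P2) Each packet is the set $\Ind P_M$ of constituents of the representations induced from a discrete packet $P_M$ of a Levi subgroup $M$, and $(M,P_M)$ is unique up to conjugacy. The standard parameter of $\Ind(P_M\otimes\chi)$ has the form
\begin{equation}\label{eq:family}
\psi_\chi=\sigma_\chi\oplus\psi_0\oplus\sigma_\chi^\vee,\qquad \sigma_\chi=\textstyle\bigoplus_i\sigma_i\otimes\chi_i .
\end{equation}
The $\sigma_i$ are irreducible and $\psi_0$ is a sum of distinct orthogonal irreducible representations. The tuple $(\chi_i)$ runs through all tuples of unitary unramified characters of $W$ as $\chi$ varies.\ps

(P3) Let $H$ be the endoscopic group of $\PGSp_{2N}$ with dual group $j(\Spin_{2n+1}\times\Spin_{2m})$. Packets $P$ of $\PGSp_{2n}(K)$ and $Q$ of $\PGSO_{2m}(K)$ give by pullback a packet $P\times Q$ of $H(K)$. The endoscopic transfer of its stable character is a nonzero linear combination of characters in a single packet $\Tran(P,Q)$, whose standard parameter is the sum of those of $P$ and $Q$. This transfer commutes with parabolic induction and with unramified twists on Levi subgroups.\ps

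Finally, we write $\phi^{\FS}(\pi):W\rightarrow\Spin_{2n+1}(\CC)$ for the Fargues--Scholze parameter of an irreducible representation $\pi$ of $\PGSp_{2n}(K)$. We use two of its properties \cite[\S I.9]{FS26}.\ps

(F1) If $f$ is a regular function on $\Spin_{2n+1}^k$, invariant under simultaneous conjugation, and if $\gamma_1,\dots,\gamma_k\in W$, then an element of the Bernstein center acts on each $\pi$ by the scalar $f(\phi^{\FS}(\pi)(\gamma_1),\dots,\phi^{\FS}(\pi)(\gamma_k))$.\ps

(F2) Let $L$ be a Levi subgroup contained in the Siegel Levi subgroup. A discrete series $\delta$ of $L(K)$ has an $\widehat L$-valued parameter $\phi_\delta$, by the correspondence for general linear groups. Every constituent $\pi$ of $\Ind\delta$ satisfies $\phi^{\FS}(\pi)\sim\phi_\delta^{\sms}$. It also satisfies $\psi(\pi)=\std\phi_\delta$, by Arthur's construction.

\section{Galois representations and the congruence relation}\label{sec:galois}

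Set $\Gamma={\rm Gal}(\overline F/F)$ and view $W$ as a subgroup of $\Gamma$. We denote by $c_w(\pi)$ the Satake parameter of $\pi$ at an unramified place $w$, and by $q_w$ the cardinality of the residue field. For $\pi\in\cA_n$, we define $\rho_\pi$ by applying \cite[Thm.~A]{KS23} to $\pi\otimes|{\rm sim}|^{n(n+1)/4}$. That theorem allows the Steinberg place to divide $\ell$. It has the following consequences, where (G3) also uses \cite{Car12}.\ps

(G1) The morphism $\rho_\pi$ is continuous, and its spinor norm is the $\frac{n(n+1)}2$-th power of the cyclotomic character. Suppose that $w$ lies over an odd prime $\neq\ell$ above which $F$ and $\pi$ are unramified. Then $\rho_\pi$ is unramified at $w$, and the semisimple part of $\rho_\pi(\Frob_w)$ is conjugate to $q_w^{-n(n+1)/4}c_w(\pi)$. These classes determine $\rho_\pi$ up to conjugacy.\ps

(G2) The Zariski closure of the image of $\std\rho_\pi$ is connected and reductive.\ps

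(G3) Arthur's transfer of $\pi$ to $\GL_{2n+1}$ is cuspidal, $\pi_v$ is tempered, and $\psi(\pi_v)$ is the Frobenius semisimplified Weil--Deligne representation of $\std\rho_\pi$ at $v$.\ps

We define $\phi_\pi$ by multiplying the Frobenius semisimplified Weil--Deligne representation of $\rho_\pi$ at $v$ by $|\cdot|^{-n(n+1)/4}$. It is a parameter, with $\std\phi_\pi\simeq\psi(\pi_v)$. More generally, let $\rho:\Gamma\rightarrow\GSpin_k(\CC)$ be any group morphism whose spinor norm is the $a$-th power of the cyclotomic character. We denote by
$$[\rho]:W\longrightarrow\Spin_k(\CC)$$
the semisimplification of $\rho_{|W}\,|\cdot|^{-a/2}$. Thus $[\rho_\pi]\sim\phi_\pi^{\sms}$.\ps

The following proposition is our only use of Shimura varieties.

\begin{prop}\label{prop:congruence}
For $\pi\in\cA_n$ and $\gamma\in W$, each eigenvalue of $\spin\phi_\pi^{\sms}(\gamma)$ is an eigenvalue of $\spin\phi^{\FS}(\pi_v)(\gamma)$.
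\end{prop}

\begin{proof}
Let $u\neq v$ be a Steinberg place of $\pi$. In \cite[\S\S7--9]{KS23}, Kret and Shin use a Shimura variety of abelian type, with reflex field $F$ and dimension $n(n+1)/2$, attached to an inner form of ${\rm GSp}_{2n}$ which is split at the finite places $\neq u$. They consider the subquotients of its cohomology on which the groups at these places act through $\pi$. The Euler characteristic of this part is a nonzero multiple of $\spin\rho_\pi$, up to duality and Tate twist. As $\pi$ has trivial central character, we may pass to the adjoint Shimura datum.

By \cite[Thm.~I, \S1.4 and \S5]{DHKZ26}, the cohomology of a Shimura variety of abelian type, at infinite level at $p$, is a stalk of the image of a sheaf on ${\rm Bun}_G$ under the Hecke operator $T_\mu$. This description respects the actions of the $p$-adic group and of $W$, up to a Tate twist by half the dimension. It yields the congruence relation (compare \cite{Kos21}): after removing the twist, $\gamma$ is annihilated by the characteristic polynomial of $r_\mu(\phi^{\FS}(\gamma))$, whose coefficients act through the Bernstein center. Here $r_\mu$ is the spin representation of the factor at $v$. On the subquotients above, the polynomial specializes to that of $\spin\phi^{\FS}(\pi_v)(\gamma)$. The twist is the one used to define $\phi_\pi$, and duality is harmless since $\spin$ is self-dual on $\Spin_{2n+1}$.
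\end{proof}

\begin{coro}\label{cor:generic}
Let $L$ and $\delta$ be as in {\rm (F2)}. There is a closed set $B$, of Haar measure zero in the group of unitary unramified characters of $L(K)$, with the following property. If $\pi\in\cA_n$ and $\pi_v$ is a constituent of $\Ind(\delta\otimes\chi)$ with $\chi\notin B$, then $\phi_\pi^{\sms}\sim\phi^{\FS}(\pi_v)$.
\end{coro}

\begin{proof}
The parameter $\phi_\delta\widehat\chi$ takes its values in the dual of the Siegel Levi subgroup. Hence
$$\std(\phi_\delta\widehat\chi)=\sigma_\chi\oplus1\oplus\sigma_\chi^\vee\quad\text{and}\quad \spin(\phi_\delta\widehat\chi)=\nu_\chi\otimes\textstyle\bigoplus_{k=0}^n\Lambda^k\sigma_\chi$$
for some character $\nu_\chi$. For each of the finitely many order $2$ characters $\eta$ of $W$, choose $\gamma_\eta$ with $\eta(\gamma_\eta)=-1$ and $|\gamma_\eta|\neq1$. Let $B$ be the set of $\chi$ such that $-1$ is an eigenvalue of $\Lambda^k\sigma_\chi^{\sms}(\gamma_\eta)$ for some $\eta$ and some $k\geq1$. This set is closed. Replacing $\sigma_\chi$ with $\sigma_\chi|\cdot|^{it}$ multiplies those eigenvalues by $|\gamma_\eta|^{ikt}$, so $B$ has measure zero.

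By Lemma~\ref{lem:X} (i) we have $\phi_\pi\sim\eta\phi_\delta\widehat\chi$ for some $\eta$. If $\eta\neq1$, then $-\nu_\chi(\gamma_\eta)$ is an eigenvalue of $\spin\phi_\pi^{\sms}(\gamma_\eta)$. Proposition~\ref{prop:congruence} and (F2) then give $\chi\in B$.
\end{proof}

We end this section with two standard applications of the trace formula. A cohomological representation has {\it regular weight} if the highest weight of its coefficient system is regular. Its archimedean components are then discrete series. We call {\it definite} an inner form of $\PGSp_{2N}$ over $F$ which is compact at all real places, and split at all finite places except possibly one place $w_0\neq v$. Such a form exists for any $w_0\neq v$: use a definite hermitian space over the quaternion algebra ramified at the real places, and also at $w_0$ if $[F:\Q]$ is odd.

\begin{lemma}\label{lem:transfer}
Let $G_1$ and $G_2$ be the split form and a definite form of $\PGSp_{2N}$, in either order. Let $u$ be a finite place such that $G_2$ is split at all other finite places. Let $\Pi$ be a discrete automorphic representation of $G_1$, cohomological of regular weight, and a twist of Steinberg at $u$. Then $G_2$ has a cuspidal representation with the same two properties, which is isomorphic to $\Pi$ at each finite place $\neq u$ where $G_1$ is split.
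\end{lemma}

\begin{proof}
This is the argument of \cite[Prop.~6.3]{KS23}. Take a test function on $G_1$ which is a Lefschetz function at infinity, a twisted Euler--Poincar\'e function at $u$, and the idempotent of a small compact open subgroup at the other nonsplit finite place, if there is one. By the simple stable trace formula (\cite{Kot88}, \cite[\S6]{KS23}), this function and its transfer to $G_2$ have the same trace on the discrete spectra. The regularity of the weight excludes characters, and ensures that all representations of $G_1$ contribute with the same sign at the places just listed. We conclude by linear independence of characters at the other places. A discrete representation which is tempered at infinity is cuspidal.
\end{proof}

\begin{lemma}\label{lem:shin}
{\rm (Shin \cite[\S\S4--5]{Shi12})}
Let $G$ be $\PGSp_{2n}$, or $\PGSO_{2m}$ with $m$ even. Fix a regular weight, a finite set $S$ of finite places, and a nonempty open subset of the tempered dual of $\prod_{w\in S}G(F_w)$. Then $G$ has a cuspidal representation of this weight whose component at $S$ lies in this subset.
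\end{lemma}

\section{Compatibility at the points of Siegel type}\label{sec:siegel}

In this section $G$ is a definite form of $\PGSp_{2N}$, with $N\geq2$. Our aim is to remove from Corollary~\ref{cor:generic} both the condition $\chi\notin B$ and the Steinberg hypothesis.

\begin{prop}\label{prop:siegel}
Let $x$ be an automorphic representation of $G$. Let $R$ be a continuous semisimple representation of $\Gamma$ with $\tr R(\Frob_w)=\tr\std c_w(x)$ for almost all $w$. Assume that its Frobenius semisimplified Weil--Deligne representation $\psi_R$ at $v$ is bounded and of Siegel type. Then there is a group morphism $\rho:\Gamma\rightarrow\GSpin_{2N+1}(\CC)$, whose spinor norm is the $\frac{N(N+1)}2$-th power of the cyclotomic character, such that:
\begin{itemize}
\item[(i)] $\std\rho\simeq R$,
\item[(ii)] $\tr\spin\rho$ is $\ell$-adically continuous, and takes the value $q_w^{-N(N+1)/4}\tr\spin c_w(x)$ at $\Frob_w$ for almost all $w$,
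\item[(iii)] $[\rho]$ is conjugate to $\phi^{\FS}(x_v)$ in $\Spin_{2N+1}(\CC)$.
\end{itemize}
\end{prop}

We first introduce the $\ell$-adic family through $x$. Choose a compact open subgroup $U^\ell=\prod_{w\nmid\ell}U_w$ which fixes a nonzero vector of $x$. The group $\bG=G(F\otimes\Q_\ell)$ acts on the compact space
$$\mathcal{X}=G(F)\backslash G(\Ad_{F,f})/U^\ell .$$
We take $U^\ell$ so small that the compact subgroups of $\bG$ act freely. Consider the $\Z_\ell$-algebra of unramified Hecke operators at the places over the odd primes $\neq \ell,p$ above which $F$ and $U^\ell$ are unramified. Let $\TT$ be the inverse limit of its images in the endomorphism rings of the finite modules $C(\mathcal{X}/U,\Z/\ell^i\Z)$, for $U\subset\bG$ compact open and $i\geq1$. This is a profinite ring which acts faithfully on $C(\mathcal{X},\Z_\ell)$.

Let $\mathfrak{Z}$ be the Bernstein center of $G(K)$ over $\Ql$, and set $\cR=\TT\otimes_{\Z_\ell}\mathfrak{Z}$. The ring $\cR$ acts on $C(\mathcal{X},\Q_\ell)\otimes\Ql$, the second factor through the Hecke algebra of $(G(K),U_v)$. Each automorphic representation $y$ with $y^{U^\ell}\neq0$ defines a morphism $\cR\rightarrow\Ql$, $a\mapsto a(y)$, which is continuous on $\TT$. If $a(y)\neq0$, then $a$ acts nontrivially.\ps

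Fix a place $u$ above $\ell$. Let $\cY$ be the set of those $y$ which have regular weight and are a twist of Steinberg at $u$. By Lemma~\ref{lem:transfer}, each $y\in\cY$ transfers to an element of $\cA_N$ with the same components at $v$ and at the unramified places. We denote its Galois representation by $\rho_y$. In particular $y_v$ is tempered, and Corollary~\ref{cor:generic} applies to $y$. The following statement is proved in the Appendix.

\begin{prop}\label{prop:density}
There is a sequence $\mu_D$ of probability measures on $\cY$ such that:
\begin{itemize}
\item[(i)] if $a\in\cR$ acts nontrivially on $C(\mathcal{X},\Q_\ell)\otimes\Ql$, then $\mu_D\{y\mid a(y)\neq0\}$ has a positive limit;
\item[(ii)] if $\delta$ is a discrete series of a Levi subgroup of $G(K)$, and $B$ is a closed set of unitary unramified characters with Haar measure zero, then
$$\mu_D\{y\mid y_v\subset\Ind(\delta\otimes\chi)\text{ for some }\chi\in B\}\longrightarrow0 .$$
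\end{itemize}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:siegel}]
{\it Step 1: the traces.} By Proposition~\ref{prop:density} (i), the compact ring $\TT$ embeds as a closed subring of $\prod_{y\in\cY}\Ql$. The functions $\tr\std c_w$ and $q_w^{-N(N+1)/4}\tr\spin c_w$ are Satake transforms of Hecke operators with coefficients in $\Z[1/q_w]$. By (G1) and the Chebotarev theorem, there are thus continuous maps $t,T:\Gamma\rightarrow\TT$ with
$$t(g)(y)=\tr\std\rho_y(g)\quad\text{and}\quad T(g)(y)=\tr\spin\rho_y(g)\qquad(y\in\cY).$$
Comparing values at Frobenius elements, we find $t(g)(x)=\tr R(g)$.\ps

{\it Step 2: the morphism $\rho$.} Consider the sets $\{y\mid a(y)\neq0\}$, for $a\in\cR$ with $a(x)\neq0$, together with the subsets of $\cY$ whose $\mu_D$-measure tends to $1$. Each of these two collections is stable under finite intersections. By Proposition~\ref{prop:density} (i), every set of the first meets every set of the second. Choose an ultrafilter on $\cY$ which contains both. We say that a property holds for {\it most} $y$ if it holds on a member of this ultrafilter.

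Let $\Omega$ be the corresponding ultrapower of $\Ql$, an algebraically closed field. We obtain a $\Ql$-algebra morphism $\theta:\cR\rightarrow\Omega$ and a group morphism $\rho_\Omega:\Gamma\rightarrow\GSpin_{2N+1}(\Omega)$. As $a(x)\neq0$ implies $\theta(a)\neq0$, evaluation at $x$ factors through $\theta(\cR)$. By Chevalley's extension theorem, it extends to a ring morphism
$${\rm sp}:\mathcal{V}\longrightarrow\Ql,$$
where $\mathcal{V}$ is a valuation ring of $\Omega$ containing $\theta(\cR)$.

The ring of invariant functions on $\GSpin_{2N+1}^k$ is integral over the subring generated by the traces of words in the faithful representation $\spin$ \cite{Vin96}. We have $\tr\spin\rho_\Omega=\theta\circ T$. Hence $f(\rho_\Omega(g_1),\dots,\rho_\Omega(g_k))$ lies in $\mathcal{V}$ for every invariant $f$ and all $g_i\in\Gamma$. The images of these elements under ${\rm sp}$ form a pseudocharacter in the sense of V.~Lafforgue. By \cite[Prop.~11.7]{Laf18}, in the form \cite[Thm.~4.5]{BHKT19} for abstract groups, there is a semisimple morphism $\rho$ with
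\begin{equation}\label{eq:spec}
f(\rho(g_1),\dots,\rho(g_k))={\rm sp}\,f(\rho_\Omega(g_1),\dots,\rho_\Omega(g_k))
\end{equation}
for all $f$ and $g_i$. It has the required spinor norm, and it satisfies (i) and (ii) by Step~1.\ps

{\it Step 3: most $y_v$ are of Siegel type.} Only finitely many components of the tempered dual of $G(K)$ have $U_v$-fixed vectors. So there is a discrete series $\delta$ of a Levi subgroup $L$ such that, for most $y$, we have $y_v\subset\Ind(\delta\otimes\chi_y)$ with $\chi_y$ unitary unramified. By (P2),
$$\psi(y_v)=\psi_0\oplus\textstyle\bigoplus_i\big(\sigma_i\chi_{y,i}\oplus(\sigma_i\chi_{y,i})^\vee\big),$$
where $\psi_0$ and the $\sigma_i$ do not depend on $y$. We claim that $\psi_0=1$.

The $\chi_{y,i}$ define unramified characters $W\rightarrow\Omega^\times$. The characteristic polynomial of $\std\rho_\Omega(g)$ has its coefficients in $\mathcal{V}$, and its constant term is a unit, so its roots lie in $\mathcal{V}^\times$. These characters thus take their values in $\mathcal{V}^\times$. Let $\chi'_i$ be their images under ${\rm sp}$, and set
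$$\psi'=\psi_0\oplus\textstyle\bigoplus_i\big(\sigma_i\chi'_i\oplus(\sigma_i\chi'_i)^\vee\big).$$
By (G3) and Step~1 we have $\psi'^{\,\sms}\simeq\psi_R^{\sms}$.

We now compare the monodromy operators. Choose $s$ in the inertia group, acting trivially in $\psi'$ and $\psi_R$, and with nonzero image under the $\ell$-adic tame character. For $k\geq 1$ set $b=(s-1)^k\in\Ql[\Gamma]$. The rank $r$ of $R(b)$ is that of the $k$-th power of the monodromy operator of $\psi_R$. The rank of $\std\rho_\Omega(b)$ is the corresponding rank for $\psi'$. As the algebra $R(\Ql[\Gamma])$ is semisimple, there is $b'\in\Ql[\Gamma]$ such that $R(bb')$ is an idempotent of rank $r$. The trace of $\Lambda^r\std\rho_\Omega(bb')$ is a universal polynomial in the traces of the powers of $\std\rho_\Omega(bb')$. It therefore specializes to $\tr\Lambda^rR(bb')=1$. This shows $\rk\std\rho_\Omega(b)\geq r$.

Lemma~\ref{lem:pure} now gives $\psi'\simeq\psi_R$. The orthogonal irreducible representations with odd multiplicity in $\psi'$ are the summands of $\psi_0$. As $\psi_R$ is of Siegel type, the claim follows. So we may assume that $L$ is contained in the Siegel Levi subgroup.\ps

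{\it Step 4: conclusion.} Let $B$ be the set that Corollary~\ref{cor:generic} attaches to $\delta$. By Proposition~\ref{prop:density} (ii), we have $\chi_y\notin B$ for most $y$. Hence $[\rho_y]\sim\phi^{\FS}(y_v)$ for most $y$.

Let $f$ be an invariant function on $\Spin_{2N+1}^k$, let $\gamma_1,\dots,\gamma_k\in W$, and let $z\in\mathfrak{Z}$ be the element given by (F1). Invariant functions are unchanged by semisimplification, so
$$f\big((\rho_\Omega(\gamma_i)|\gamma_i|^{-N(N+1)/4})_i\big)=\theta(z).$$
Apply ${\rm sp}$ and use \eqref{eq:spec}. We find that $f$ takes the value $z(x)$ on $([\rho](\gamma_i))_i$, and this is also its value on $(\phi^{\FS}(x_v)(\gamma_i))_i$. Two semisimple morphisms with the same pseudocharacter are conjugate, which proves (iii).
\end{proof}

\section{The doubling argument}\label{sec:doubling}

{\bf Notation:} {\it We fix a discrete packet $P_M$ of a Levi subgroup $M$ of $\PGSp_{2n}(K)$. We set $P_\chi=\Ind(P_M\otimes\chi)$ and write $\psi_\chi=\sigma_\chi\oplus\psi_0\oplus\sigma_\chi^\vee$ as in \eqref{eq:family}. We let $m$ be the even integer in $\{n+1,n+2\}$, and $N=n+m$.}\ps

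Note that $\X(\psi_0)\subset\X(\psi_\chi)$ for all $\chi$. We first construct the auxiliary representation.

\begin{lemma}\label{lem:tau}
Let $\pi_1,\dots,\pi_k\in\cA_n$, and let $w_i\neq v$ be a Steinberg place of $\pi_i$. There is a cuspidal representation $\tau$ of $\PGSO_{2m}(\Ad_F)$ such that:
\begin{itemize}
\item[(a)] $\psi_0\oplus\psi(\tau_v)$ is of Siegel type, and $\X(\psi(\tau_v))\subset\X(\psi_0)$;
\item[(b)] $\tau$ is Steinberg at each $w_i$, and a discrete series at each real place; at such a place, the infinitesimal characters of $\pi_i$ and $\tau$ together form a regular infinitesimal character of $\PGSp_{2N}$;
\item[(c)] Arthur's transfer of $\tau$ to $\GL_{2m}$ is cuspidal; it has a semisimple Galois representation $R_\tau:\Gamma\rightarrow\SO_{2m}(\Ql)$, whose Frobenius semisimplified Weil--Deligne representation at $v$ is $\psi(\tau_v)$;
\item[(d)] the set of $g\in\Gamma$ such that $R_\tau(g)$ or some $\std\rho_{\pi_i}(g)$ has the eigenvalue $-1$ is closed and has Haar measure zero.
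\end{itemize}
\end{lemma}

\begin{proof}
Add $2m-2n-1$ copies of the trivial representation to the standard parameter of $\Ind P_M$. The result lifts to $\Spin(2m)$, so by (P1) it is the standard parameter of a tempered representation of $\PGSO_{2m}(K)$. By (P2), the members of its component of the tempered dual have standard parameters $\sigma'\oplus\psi_0'\oplus\sigma'^{\vee}$. Here $\psi_0'$ is obtained from $\psi_0$ by adding or removing the trivial representation, and the irreducible summands of $\sigma'$ vary by independent unramified twists. On a dense open subset, none of these summands is self-dual. Any $\tau_v$ in this subset satisfies (a).

Choose a further finite place $w'\nmid\ell$, distinct from $v$. Choose integers $b_1>\dots>b_m$ with $b_i-b_{i+1}\geq2$, all larger than the entries of the infinitesimal characters of the $\pi_i$. Lemma~\ref{lem:shin} gives a $\tau$ which satisfies (a) and (b), is Steinberg at $w'$, and has infinitesimal character $(b_1,\dots,b_m)$ at each real place.

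No two of the numbers $\pm b_i$ differ by $1$, so the Arthur parameter of $\tau$ is generic. Its localization at $w'$ is $S_{2m-1}\oplus1$. It is thus cuspidal, or has a quadratic character as a summand. The second case is excluded, as no $b_i$ vanishes. The representation $R_\tau$, its orthogonality and its local behavior are then given by \cite[Thm.~2.1.1]{BGGT14}, which incorporates \cite{BC11} and \cite{Car12}. This proves (c).

For (d), it suffices to show that $\det(1+h)$ does not vanish identically on any connected component of the Zariski closures of the images. For $\std\rho_{\pi_i}$ this is clear from (G2). Let $J\subset\SO_{2m}$ be the closure for $R_\tau$. It is reductive. The monodromy at $w'$ shows that $J^0$ contains a principal ${\rm SL}_2$ of $\SO_{2m}$, which is then principal in $J^0$. The principal morphisms ${\rm SL}_2\rightarrow J^0$ are all $J^0$-conjugate, and the centralizer of ours in $\SO_{2m}$ is $\{\pm1\}$. Hence $J\subset\pm J^0$. By Sen's theorem, $J^0$ contains a Hodge--Tate cocharacter, whose weights $\pm b_i$ are all nonzero. For a general element $h$ of its image, neither $h$ nor $-h$ has the eigenvalue $-1$.
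\end{proof}

\begin{prop}\label{prop:lift}
Keep these notations, and let $Q$ be the packet of $\tau_v$. Let $\pi$ be one of the $\pi_i$, and let $P$ be the packet of $\pi_v$. There is an automorphic representation $x$ of a definite form of $\PGSp_{2N}$ with $x_v\in\Tran(P,Q)$ and $c_w(x)\sim j(c_w(\pi),c_w(\tau))$ for almost all $w$.
\end{prop}

\begin{proof}
Let $w_0$ be the chosen Steinberg place of $\pi$, and let $G$ be a definite form which is split at the other finite places. Set $c_w=j(c_w(\pi),c_w(\tau))$, and let $P_w$ and $Q_w$ be the packets of $\pi_w$ and $\tau_w$. We use the part of the stable trace formula of $G$ which belongs to the family $c=(c_w)$ \cite[\S3.3]{Art13}:
$$\sum_{c(x)=c}m(x)\tr x(f)=\sum_{H'}\iota(G,H')\,S^{H'}_{{\rm disc},c}(f^{H'}).$$
The dual group is simply connected, so the elliptic endoscopic groups $H'$ are split, and their list is the same over $F$ and over $F_{w_0}$. Let $H$ be the one in (P3).

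Transfer identifies the space of orbital integrals of cuspidal functions on $G(F_{w_0})$ with the direct sum, over the $H'$, of the spaces of stable cuspidal orbital integrals which are invariant under the outer automorphisms of the datum \cite[Prop.~3.5]{Art96}. The packet $P_{w_0}\times Q_{w_0}$ is discrete. So we may choose $f_{w_0}$ whose transfers to all $H'\neq H$ vanish, and whose transfer to $H$ has nonzero stable trace on this packet. Only the term of $H$ remains.

The transfers of $\pi$ and $\tau$ to general linear groups are cuspidal, of odd and even degree. By strong multiplicity one, their product is the only Arthur parameter of ${\rm Sp}_{2n}\times\SO_{2m}$ which contributes to that term. Its component group is trivial, so Xu's stable multiplicity formula applies \cite[Thm.~5.21]{Xu18}. It says that the contribution of this parameter is a positive multiple of
$$\sum_\omega\prod_wf_w^H\big((P_w\times Q_w)\otimes\omega_w\big),$$
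where $\omega$ runs through the Hecke characters with $\omega^2=1$. The term of $\omega$ belongs to $c$ only if $\omega(\Frob_w)c_w\sim c_w$ for almost all $w$. By \eqref{eq:spin} and Lemma~\ref{lem:tau} (d), we have $\tr\spin c_w\neq0$ on a set of places of density one. This forces $\omega=1$, and therefore
$$\sum_{c(x)=c}m(x)\tr x(f)=C\prod_wf_w^H(P_w\times Q_w),\qquad C\neq0 .$$

Each factor on the right can be made nonzero. This has been arranged at $w_0$, and follows from (P3) at the other finite places. At a real place, the infinitesimal character is regular by Lemma~\ref{lem:tau} (b), so Shelstad's character identities show that the factor is a nonzero multiple of an irreducible character of the compact group $G(F_w)$. As a distribution in $f_v$, the right side is a combination of characters in $\Tran(P,Q)$. We conclude by linear independence of characters.
\end{proof}

We can now prove the key result of the paper.

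\begin{thm}\label{thm:family}
There is an $\widehat M$-valued parameter $\phi_M$ with the following property: for all $\pi\in\cA_n$ and all $\chi$ such that $\pi_v\in P_\chi$, we have $\phi_\pi\sim\phi_M\widehat\chi$.
\end{thm}

\begin{proof}
By (P1), we may choose an $\widehat M$-valued lift $\phi$ of the tuple $((\sigma_i),\psi_0)$. It satisfies $\std(\phi\widehat\chi)=\psi_\chi$ for all $\chi$. We look for $\phi_M$ among the finitely many quadratic twists $\eta_0\phi$. It is thus enough to find an $\eta_0$ which works for a given nonempty finite set of pairs $(\pi_1,\chi^{(1)}),\dots,(\pi_k,\chi^{(k)})$.

Choose $\tau$ as in Lemma~\ref{lem:tau}, and let $x_i$ be the lift of $(\pi_i,\tau)$ given by Proposition~\ref{prop:lift}. By Lemma~\ref{lem:tau} (a), Proposition~\ref{prop:siegel} applies to $x_i$ and $R=\std\rho_{\pi_i}\oplus R_\tau$. Let $\rho_i$ be the morphism that it provides. After conjugating it, we may assume $\std\rho_i=(\std\rho_{\pi_i},R_\tau)$. We then have
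$$\rho_i=j(\rho_{\pi_i},r_i)$$
for a unique group morphism $r_i:\Gamma\rightarrow\GSpin_{2m}(\CC)$, and $\std r_i=R_\tau$.\ps

We first show that $r_i$ does not depend on $i$. We have $r_i=\lambda_ir_1$ for some group morphism $\lambda_i:\Gamma\rightarrow\CC^\times$. The identity
$$\tr\spin\rho_i\cdot\tr\spin\rho_{\pi_1}=\tr\spin\rho_1\cdot\tr\spin\rho_{\pi_i}$$
holds at almost all Frobenius elements, by (G1), \eqref{eq:spin} and Proposition~\ref{prop:siegel} (ii). By continuity it holds on $\Gamma$. Using \eqref{eq:spin} again, we may rewrite it as
$$(\lambda_i-1)\cdot\tr\spin\rho_{\pi_i}\cdot\tr\spin\rho_{\pi_1}\cdot\tr\spin r_1=0 .$$
By Lemma~\ref{lem:tau} (d), the subgroup $\ker\lambda_i$ contains a set of measure one, so it is all of $\Gamma$. We may thus set $r=[r_1]=\dots=[r_k]$. We have $\std r\simeq\psi(\tau_v)^{\sms}$, and Proposition~\ref{prop:siegel} (iii) reads
\begin{equation}\label{eq:global}
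j(\phi_{\pi_i}^{\sms},r)\sim\phi^{\FS}(x_{i,v}).
\end{equation}

We next compute the right side. Let $M^+$ be the Levi subgroup of $\PGSp_{2N}$ with the same general linear factors as $M$. The morphism $j$ identifies the connected centers of $\widehat M$ and $\widehat{M^+}$, hence also the unramified characters of $M(K)$ and $M^+(K)$. By (P3), there is a packet $P^+$ of $M^+(K)$ with
$$\Tran(P_\chi,Q)=\Ind(P^+\otimes\chi)\quad\text{for all }\chi .$$
On the symplectic factor, $P^+$ has the standard parameter $\psi_0\oplus\psi(\tau_v)$, which is of Siegel type. Hence $P^+$ is induced from a discrete series $\delta$ of a Levi subgroup $L\subset M^+$ which is contained in a Siegel Levi subgroup. By (F2), every member of $\Tran(P_\chi,Q)$ has Fargues--Scholze parameter $\phi_\delta^{\sms}\widehat\chi$.

The group $\widehat{M^+}/\{\pm1\}$ is a product of general linear groups and of an odd special orthogonal group. The images of $\phi_\delta^{\sms}$ and $j(\phi^{\sms},r)$ in each factor are isomorphic representations, hence are conjugate. So there is a morphism $\eta_0:W\rightarrow\{\pm1\}$ such that $\phi_\delta^{\sms}$ and $\eta_0\,j(\phi^{\sms},r)$ are conjugate under $\widehat{M^+}$. This group centralizes every $\widehat\chi$. Thus, with $\phi_i=\phi\,\widehat{\chi^{(i)}}$, we have for all $i$
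\begin{equation}\label{eq:local}
\phi^{\FS}(x_{i,v})\sim\eta_0\,j(\phi_i^{\sms},r).
\end{equation}

By Lemma~\ref{lem:X} (i), we may write $\phi_{\pi_i}\sim\eta_i\phi_i$. Formulas \eqref{eq:global} and \eqref{eq:local} show that multiplication by $\eta_i\eta_0$ preserves the conjugacy class of $j(\phi_i^{\sms},r)$. By Lemma~\ref{lem:X} (ii) and (iii), and Lemma~\ref{lem:tau} (a), we obtain
$$\eta_i\eta_0\in\X(\std\phi_i)\cdot\X(\psi(\tau_v))=\X(\std\phi_i).$$
In particular $\eta_0$ is continuous. Lemma~\ref{lem:X} (ii) gives $\phi_{\pi_i}\sim\eta_0\phi_i$ for all $i$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $(M,P_M)$, say that $\chi$ is {\it global} if $P_\chi$ contains $\pi_v$ for some $\pi\in\cA_n$ of regular weight. The global characters are dense, by Lemma~\ref{lem:shin}. As $\Spin(2n+1)$ is compact, two continuous families of parameters which are conjugate for a dense set of $\chi$ are conjugate for all $\chi$. This proves that (i) and (ii) determine $\cL$.

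For the existence, define $\cL(P_\chi)$ as the class of $\phi_M\widehat\chi$, with $\phi_M$ as in Theorem~\ref{thm:family}. Suppose that a packet has two such presentations. By (P2) they are conjugate, so they extend to two parametrizations of the same family of packets. The two resulting families of parameters are conjugate at the global characters, by Theorem~\ref{thm:family}, hence everywhere. So $\cL$ is well defined. It satisfies (i), (ii) and (L1).

A quadratic character $\eta$ of $W$ extends to a quadratic character $\omega$ of $\Gamma$, and (G1) gives $\rho_{\pi\otimes\omega}\sim\omega\rho_\pi$. Hence $\cL(P_\chi\otimes\eta)=\eta\cL(P_\chi)$ for global $\chi$, and then for all $\chi$. Now fix a representation $\psi$ which lifts to $\Spin(2n+1)$. By (P1) and Lemma~\ref{lem:X}, the packets above $\psi$ and the classes of parameters above $\psi$ are two principal homogeneous spaces under ${\rm Hom}(W,\{\pm1\})/\X(\psi)$. The equivariant map $\cL$ between them is bijective.

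Finally, assume that $M$ is contained in the Siegel Levi subgroup, so that $P_M=\{\delta\}$. Let $\chi$ be global, and let $\pi\in\cA_n$ have regular weight, with $\pi_v\in P_\chi$. Lemma~\ref{lem:transfer} transfers $\pi$ to a definite form of $\PGSp_{2n}$. Apply Proposition~\ref{prop:siegel} to this transfer, with $N=n$ and $R=\std\rho_\pi$. After conjugation, the resulting morphism $\rho$ is $\lambda\rho_\pi$ for some character $\lambda$. It has the same spin trace as $\rho_\pi$, and this trace is nonzero almost everywhere by (G2), so $\lambda=1$. We obtain $\phi_\pi^{\sms}\sim\phi^{\FS}(\pi_v)\sim\phi_\delta^{\sms}\widehat\chi$. Lemma~\ref{lem:X} then gives $\phi_\pi\sim\phi_\delta\widehat\chi$. By density, $\cL(P_\chi)$ is the class of $\phi_\delta\widehat\chi$ for all $\chi$.
\end{proof}

Corollary~\ref{cor:main} follows from property (i) and the injectivity of $\cL$.

\appendix
\section{}

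We prove here Proposition~\ref{prop:density}, with the notations of Section~\ref{sec:siegel}. Let $d$ be the dimension of $\bG$ over $\Q_\ell$. Let $E$ be a sufficiently large finite extension of $\Q_\ell$, with ring of integers $O$ and residue field $\FF$. For $U\subset\bG$ compact open, and $V$ a finite dimensional continuous representation of $U$ over $E$, we set
$$\mathcal{M}(U,V)=(C(\mathcal{X},E)\otimes V)^U .$$
This space has dimension $|\mathcal{X}/U|\dim V$. For $V$ algebraic, it is the space of automorphic forms on $G$ of level $UU^\ell$ and weight $V$.

The group $G$ is the automorphism group of a central simple $F$-algebra $A$ with a symplectic involution $*$, so $\bG$ acts linearly on $A_\ell=A\otimes_\Q\Q_\ell$. Let $V_D$ be the space of $E$-valued functions on $\bG$ which are polynomials of degree $\leq D$ in the matrix coefficients of this action. The group $\bG$ acts on $V_D$ by right translations. The dimension of $V_D$ has order of magnitude $D^d$. Moreover, $V_D$ is a sum of irreducible algebraic representations with highest weights of size ${\rm O}(D)$, each occurring with multiplicity equal to its dimension.\ps

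The first lemma reduces a bound for growing weight to Harris' bound for growing level \cite{Har79}. For products of ${\rm SL}_2$, bounds of this kind for individual weights are due to Fu \cite{Fu24}.

\begin{lemma}\label{lem:kernel}
Each compact open subgroup $U\subset\bG$ has arbitrarily small open normal uniform subgroups $U_0$ with the following property: every nonzero $s\in O[[U_0]]$ has a kernel of dimension ${\rm O}(D^{d-1})$ on $V_D$.
\end{lemma}

\begin{proof}
Choose an order $\mathfrak{O}\subset A_\ell$ which is stable under $U$ and $*$, and a large integer $e$. Set
$$\mathfrak{L}=\{Y\in\ell^e\mathfrak{O}\mid Y^*=-Y\}\simeq\Z_\ell^d\quad\text{and}\quad U_i=\{g\in1+\ell^{e+i}\mathfrak{O}\mid gg^*=1\}.$$
The groups $U_i=\exp(\ell^i\mathfrak{L})$ embed in $U$ as open normal subgroups, and $U_0$ is uniform. The Cayley transform $c(Y)=(1+Y/2)(1-Y/2)^{-1}$ is a bijection $\mathfrak{L}\rightarrow U_0$. It matches the cosets of $\ell^i\mathfrak{L}$ with those of $U_i$, because
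$$c(Y)-c(Y')=(1-Y/2)^{-1}(Y-Y')(1-Y'/2)^{-1}.$$

Let $\Delta(Y)$ be the determinant of multiplication by $1-Y^2/4$ on $A_\ell$. It is congruent to $1$ modulo $\ell$ on $\mathfrak{L}$. For $f\in V_D$ we have $f\circ c=h/\Delta^D$, where $h$ is a polynomial of degree $\leq CD$ and $C$ is a constant. Assume $f(U_0)\subset O$. Then $h$ is $O$-valued on $\Z_\ell^d$, so it is an $O$-linear combination of products of binomial coefficients $\binom{Y_j}{k_j}$ with $k_j\leq CD$. Let $i$ be minimal with $\ell^i>CD$. By Lucas' theorem, these products modulo $\ell$ depend only on $Y$ modulo $\ell^i$.

As $U_0$ is Zariski dense, the $f\in V_D$ with $f(U_0)\subset O$ form a $U_0$-stable lattice, which is saturated in $C(U_0,O)$. We have just shown that its reduction embeds in the regular representation $\FF[U_0/U_i]$. We may assume that the reduction $\overline s\in\FF[[U_0]]$ is nonzero. It is then enough to bound the dimension of the kernel of $\overline s$ on $\FF[U_0/U_i]$, which is also that of its cokernel.

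The graded ring of $\FF[[U_0]]$ is $\FF[X_1,\dots,X_d]$, where the $X_j$ are the symbols of $g_j-1$ for generators $g_j$ of $U_0$ \cite[Thm.~7.24]{DDMS99}. The element $(g_j-1)^{\ell^i}$ vanishes in $\FF[U_0/U_i]$. So the cokernel has dimension at most
$$\dim\FF[X_1,\dots,X_d]/({\rm gr}\,\overline s,X_1^{\ell^i},\dots,X_d^{\ell^i})\leq\deg({\rm gr}\,\overline s)\,\ell^{i(d-1)}.$$
For the last inequality, replace ${\rm gr}\,\overline s$ by its leading monomial. We conclude as $\ell^i\leq\ell CD$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $a$ be a nonzero continuous $\bG$-equivariant endomorphism of $C(\mathcal{X},E)$. There is a number $r(a)>0$ such that, for every compact open subgroup $U\subset\bG$,
$$\rk\big(a\mid\mathcal{M}(U,V_D)\big)\,/\dim\mathcal{M}(U,V_D)\longrightarrow r(a).$$
\end{lemma}

\begin{proof}
The space $\mathcal{X}$ is a union of $h$ free $U$-orbits. So $a$ is given by a nonzero $h\times h$ matrix over $O[[U]][1/\ell]$, and it acts through this matrix on $\mathcal{M}(U,V)\simeq V^h$.

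A finite normal subgroup of $U$ centralizes an open subgroup, hence is trivial since $G$ is adjoint. By \cite[Thm.~A]{AB07} the ring $\FF[[U]]$ is prime, hence so is $O[[U]]$. Take $U_0$ as in Lemma~\ref{lem:kernel}. The ring $O[[U_0]]$ is a noetherian domain, and $O[[U]]$ is its crossed product with $U/U_0$. Inverting the nonzero elements of $O[[U_0]]$ thus gives the classical ring of fractions $\mathcal{Q}$ of $O[[U]]$, which is simple artinian. Define $r(a)>0$ as the quotient of the lengths of the $\mathcal{Q}$-modules $a\mathcal{Q}^h$ and $\mathcal{Q}^h$.

Let $e$ be the length of $\mathcal{Q}$. The direct sum of $e$ copies of $a$ has free kernel, image and cokernel over $\mathcal{Q}$. It is therefore equivalent to a diagonal matrix $I$ with $r(a)he$ entries equal to $1$, the others being $0$. Clearing denominators, we get
$$b\,a^{\oplus e}\,b'=s\,I\,s',$$
where $s,s'\in O[[U_0]]$ are nonzero, and the matrices $b,b'$ over $O[[U]]$ are invertible over $\mathcal{Q}$. Each of $b$ and $b'$ divides a scalar matrix with a nonzero entry in $O[[U_0]]$. By Lemma~\ref{lem:kernel}, the kernels of $b,b',s,s'$ on $V_D^{he}$ have dimension ${\rm O}(D^{d-1})$. This gives the limit for $U$.

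Let $U'\subset U$ be open, and take $U_0\subset U'$. The same argument applies to the representations $V_D\otimes E[U/U']$, with the same limit. We have $\mathcal{M}(U',V_D)=\mathcal{M}(U,V_D\otimes E[U/U'])$, compatibly with $a$. So $r(a)$ does not depend on $U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Fix a chamber in the building of $G(F_u)$. Its dimension is positive, since $N\geq2$. For each face $\sigma$ of this chamber, let $U_{u,\sigma}$ be its stabilizer in the image of the simply connected cover, and let $\epsilon_\sigma=(-1)^{{\rm codim}\,\sigma}$. If $\pi$ is an irreducible unitary representation of $G(F_u)$ which is not a character, then $\sum_\sigma\epsilon_\sigma\dim\pi^{U_{u,\sigma}}$ is $1$ if $\pi$ is a twist of Steinberg, and $0$ otherwise \cite[Ch.~XI]{BW00}.

Fix compact open subgroups at the other places above $\ell$, and let $U_\sigma\subset\bG$ be their product with $U_{u,\sigma}$. The number $\kappa=\sum_\sigma\epsilon_\sigma|\mathcal{X}/U_\sigma|$ is a positive multiple of $\sum_\sigma\epsilon_\sigma/{\rm vol}(U_{u,\sigma})$. It is positive, by Serre's computation of the Euler--Poincar\'e measure \cite[\S3]{Ser71}.

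For an automorphic representation $y$, let $m_D(y)$ be the alternating sum, with the signs $\epsilon_\sigma$, of the dimensions of the $y$-isotypic parts of the spaces $\mathcal{M}(U_\sigma,V_D)$. If $y_u$ is a character, then $y$ is a character by strong approximation, so its weight is not regular. Hence for $y$ of regular weight we have $m_D(y)\geq0$, and $m_D(y)=0$ unless $y\in\cY$. The nonregular highest weights lie on finitely many hyperplanes, so by Weyl's dimension formula they account for a subspace of $V_D$ of dimension ${\rm O}(D^{d-1})$. We obtain
$$\sum_{y\in\cY}m_D(y)=\kappa\dim V_D+{\rm O}(D^{d-1}).$$
For large $D$, define $\mu_D$ as the probability measure on $\cY$ proportional to $m_D$.

Let $a$ be as in (i), and choose $E$ so that $a$ is defined over $E$. It acts on the $y$-isotypic part by the scalar $a(y)$. So
$$\sum_{y\in\cY,\ a(y)\neq0}m_D(y)=\sum_\sigma\epsilon_\sigma\rk\big(a\mid\mathcal{M}(U_\sigma,V_D)\big)+{\rm O}(D^{d-1}).$$
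By Lemma~\ref{lem:rank}, $\mu_D\{y\mid a(y)\neq0\}$ tends to $r(a)>0$. This proves (i).

For (ii), give $U_v$ the volume $1$, and let $f$ be in the Hecke algebra of $(G(K),U_v)$. The trace formula reads
$$\tr\big(f\mid\mathcal{M}(U_\sigma,V_D)\big)=f(1)\dim\mathcal{M}(U_\sigma,V_D)+\sum_\gamma c_\gamma\tr(\gamma\mid V_D).$$
Here $\gamma$ runs through a finite subset of $G(F)\smallsetminus\{1\}$, and neither this subset nor the $c_\gamma$ depend on $D$. Such a $\gamma$ is noncentral in every simple factor of the compact group $G(F\otimes\mathbb{R})$. By Weyl's character formula, the normalized irreducible characters at $\gamma$ tend to $0$ as the dimension grows. Hence $\tr(\gamma\mid V_D)=o(\dim V_D)$. Taking the alternating sum over $\sigma$, we find
$$\sum_{y\in\cY}\mu_D(y)\,\frac{\tr y_v(f)}{\dim y_v^{U_v}}\longrightarrow f(1).$$
All the $y_v$ are tempered, so the left sides extend to states on the reduced $C^*$-completion of the Hecke algebra. The convergence then holds on the whole completion. By Harish-Chandra's Plancherel theorem \cite{Wal03}, the center of this completion contains the continuous functions on the compact space of conjugacy classes of pairs $(L,\delta\otimes\chi)$ with $\Ind(\delta\otimes\chi)^{U_v}\neq0$. On these functions, the limit state is given by a measure which is absolutely continuous in $\chi$. The image of $B$ in this space is closed and has measure zero, so its measure for the image of $\mu_D$ tends to $0$.
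\end{proof}

\end{document}
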